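\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\usepackage{enumitem}
\setlist[enumerate]{label=\arabic*., ref=\arabic*}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\HH}{\mathbb H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\sys}{sys}

\title{A cubic bound in the effective Ehrenpreis conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kahn and Markovi\'c proved that any two closed hyperbolic surfaces have finite covers at Teichm\"uller distance at most $\epsilon$. Luo bounded the degrees by $\epsilon^{-k}$, with an exponent $k$ that depends on the surfaces. We prove that degree $O(\epsilon^{-3})$ suffices for every pair of surfaces. The construction uses neither pants nor mixing. The resulting correspondence approximates every local isometry between the two surfaces, and among correspondences with this property the order $\epsilon^{-3}$ is sharp. Without that requirement, we show that no exponent below $1$ works for all pairs.
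\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Main Results}
All hyperbolic surfaces below are oriented. The Teichm\"uller distance $d_T(S_1,S_2)$ between closed surfaces of equal genus is the least value of $\log K(f)$, where $K(f)$ is the dilatation of a quasiconformal map $f:S_1\to S_2$. Given closed hyperbolic surfaces $M$ and $N$, let $D_{M,N}(\epsilon)$ be the least degree of a connected cover of $M$ that lies within distance $\epsilon$ of a cover of $N$. The degree of the cover of $N$ is then $D_{M,N}(\epsilon)\chi(M)/\chi(N)$.

The Ehrenpreis conjecture, a theorem of Kahn and Markovi\'c \cite{KM}, says that $D_{M,N}(\epsilon)$ is finite. Luo \cite{Luo} made their good pants homology effective and obtained $D_{M,N}(\epsilon)\le\epsilon^{-k}$ for small $\epsilon$. To our knowledge this is the best previous bound. The exponent $k=k(M,N)$ found there comes from the mixing rates of the two geodesic flows, and it grows without bound as the spectral gaps shrink. We replace it by $3$.

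\begin{theorem}[Cubic Ehrenpreis]\label{main}
For any closed hyperbolic surfaces $M$ and $N$ there is a constant $C$ with the following property. For every $0<\epsilon\le1$ there are connected covers $M_\epsilon\to M$ and $N_\epsilon\to N$ of degree at most $C\epsilon^{-3}$, and an orientation-preserving $e^{\epsilon/2}$-bilipschitz diffeomorphism $M_\epsilon\to N_\epsilon$. In particular,
\[
D_{M,N}(\epsilon)\le C\epsilon^{-3}.
\]
\end{theorem}

Our covers have a further property, for which the exponent $3$ is optimal. Fix a closed disc $\mathbb D$ of radius $1$ in the hyperbolic plane $\HH$, and let $M'\to M$ be a cover. Call a map $f:M'\to N$ \emph{$\epsilon$-ubiquitous} if, for all orientation-preserving local isometries $\alpha:\mathbb D\to M$ and $\beta:\mathbb D\to N$, some lift $\alpha':\mathbb D\to M'$ of $\alpha$ satisfies $\sup_{\mathbb D}d(f\circ\alpha',\beta)\le\epsilon$.

\begin{theorem}\label{ubiq}
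In Theorem \ref{main}, the composite map $M_\epsilon\to N_\epsilon\to N$ can be taken $\epsilon$-ubiquitous. Conversely, a cover of $M$ that admits an $\epsilon$-ubiquitous map to $N$ has degree at least $C^{-1}\epsilon^{-3}$, where $C=C(M,N)$.
\end{theorem}

For unrestricted covers we prove a weaker lower bound. It sharpens \cite[Theorem 2]{Luo}, which gives an unspecified positive exponent for the same pairs.

\begin{theorem}\label{lower}
Suppose that $M$ and $N$ are non-commensurable arithmetic closed surfaces with the same invariant trace field. Then there is $C$ such that, for $0<\epsilon\le1/2$,
\[
D_{M,N}(\epsilon)\ge \frac{1}{C\,\epsilon\,\log^2(1/\epsilon)}.
\]
\end{theorem}

Two non-isomorphic indefinite quaternion division algebras over $\mathbb Q$ give such a pair. So the infimum of the exponents valid for all pairs lies in $[1,3]$. We do not determine it.

\begin{remark}
The following heuristic, which is not used below, suggests that the answer is $3$. Up to factors exponential in $n$, each surface has about $n^{2n}$ covers of genus $n$. One expects the thick part of moduli space to need about $n^{2n}\epsilon^{-6n}$ balls of radius $\epsilon$ (see \cite{FKM} for fixed $\epsilon$). Independent random points would begin to share a ball when $n\asymp\epsilon^{-3}$.
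\end{remark}

\subsection{Finite models}\label{models}
Put $G=\mathrm{PSL}_2(\mathbb R)$, $M=\Gamma\backslash\HH$, $N=\Lambda\backslash\HH$ and $F=\Lambda\backslash G$. Give $F$ the metric induced by a left-invariant Riemannian metric on $G$, and let $\vol$ be its Haar probability measure. The group $\Gamma$ acts on the closed $3$-manifold $F$ on the right and preserves $\vol$. Unless a subscript says otherwise, implied constants depend only on $M$, $N$ and fixed auxiliary choices.

For the upper bounds we may replace $M$ by a connected $5$-fold cover, so we assume that $M$ has genus $g\ge6$. Choose standard generators $a_i,b_i$ of $\Gamma$, write $[a,b]=aba^{-1}b^{-1}$, and set
\begin{equation}\label{relation}
z=[a_1,b_1][a_2,b_2][a_3,b_3]=[b_g,a_g]\cdots[b_4,a_4].
\end{equation}
Let $\cA=\{a_1,b_1,\dots,a_g,b_g,z\}$.

\begin{definition}
A \emph{$\delta$-model} is a finite transitive right $\Gamma$-set $\Omega$ with a map $\phi:\Omega\to F$ such that $d(\phi(\omega a),\phi(\omega)a)\le\delta$ for all $\omega\in\Omega$ and $a\in\cA$.
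\end{definition}

\begin{theorem}[Finite Model]\label{model}
There is a constant $C$ such that, for every sufficiently small $\delta>0$, there is a $C\delta$-model $(\Omega,\phi)$ with $|\Omega|\le C\delta^{-3}$ and with $\phi(\Omega)$ $C\delta$-dense in $F$.
\end{theorem}

This viewpoint is due to Bowen \cite{B1,B2}. In \cite{B2} he constructs such approximations for free groups, without a bound on their size, from the weights that Haar measure puts on a partition of $F$. He leaves the case of surface groups open, and observes that an invariant measure alone cannot suffice there. The additional input in our proof is that the embedding $\Gamma\to G$ can be deformed.

\subsection{Proof of Theorems \ref{main} and \ref{ubiq}}
It is enough to treat small $\epsilon$. Take $(\Omega,\phi)$ from Theorem \ref{model}. Let $M'$ be the quotient of $\Omega\times\HH$ by $(\omega\gamma,p)\sim(\omega,\gamma p)$. It is a connected cover of $M$ of degree $|\Omega|$.

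Fix a smooth compactly supported $\psi\ge0$ on $\HH$ with $\sum_{\gamma\in\Gamma}\psi(\gamma^{-1}p)=1$. For given $(\omega,p)$, consider the points
\[
\phi(\omega\gamma)\gamma^{-1}p\in N\qquad\text{with }\psi(\gamma^{-1}p)\ne0 .
\]
They lie within $O(\delta)$ of one another, because the quotients $\gamma_1^{-1}\gamma_2$ of the elements involved belong to a fixed finite set. Let $f(\omega,p)$ be their barycentre with weights $\psi(\gamma^{-1}p)$: lift them to a small ball in the hyperboloid model, average, normalize and project. Reindexing the sum shows that $f(\omega\gamma,p)=f(\omega,\gamma p)$. So $f$ is a smooth map $M'\to N$.

For $p$ in any fixed compact set, only finitely many $\gamma$ occur, and $\phi(\omega\gamma)\gamma^{-1}=\phi(\omega)u_\gamma$ with $u_\gamma\in G$ at distance $O(\delta)$ from the identity. On such a set, $f(\omega,\cdot)$ is therefore $O(\delta)$-close in $C^1$ to the local isometry $p\mapsto\phi(\omega)p$. Hence $f$ is an orientation-preserving local diffeomorphism that distorts lengths by a factor $1+O(\delta)$. As $M'$ is closed, $f$ is a covering map. Let $N'$ be $M'$ with the metric pulled back by $f$. Taking $\delta$ to be a small multiple of $\epsilon$ proves Theorem \ref{main}.

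The local isometries in the definition of ubiquity have the form $\alpha(p)=\Gamma qp$ and $\beta(p)=yp$, with $q$ in a fixed compact subset of $G$ and $y\in F$. Choose $\omega$ with $d(\phi(\omega),yq^{-1})=O(\delta)$. The lift $\alpha'(p)=(\omega,qp)$ then has $d(f\alpha',\beta)=O(\delta)$ on $\mathbb D$, as required.

For the converse, fix $\alpha$. The uniform distance on $\mathbb D$ between the maps $p\mapsto yp$ and $p\mapsto y'p$ is at least a constant times $d(y,y')$. Thus each lift of $\alpha$ serves a set of $y\in F$ of diameter $O(\epsilon)$, and so of volume $O(\epsilon^3)$. These sets cover $F$, and the number of lifts is the degree. \qed

\subsection{Proof of Theorem \ref{lower}}
As in \cite{Luo}, we play the discreteness of traces against Wolpert's lemma \cite[Lemma 3.1]{W}: a $K$-quasiconformal map changes the length of each closed geodesic by a factor at most $K$. The gain comes from using only three short loops.

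Let $\mathbf k$ be the common invariant trace field, of degree $d$, and let $\Gamma^{(2)},\Lambda^{(2)}$ be the finite-index subgroups generated by squares. We use the following facts (\cite{T}, \cite[Chapters 3 and 8]{MR}). Traces in these subgroups are integers of $\mathbf k$ whose other conjugates lie in $[-2,2]$. Two non-commuting elements of either subgroup generate its invariant quaternion algebra over $\mathbf k$. If the two algebras are isomorphic over $\mathbf k$, then $M$ and $N$ are commensurable. Taking norms, the first fact shows that distinct absolute values of traces differ by at least $4^{1-d}$.

Let $f:M'\to N'$ be an $e^\epsilon$-quasiconformal map between covers, where $M'\to M$ has degree $n$. There is a subgroup $\Gamma'\le\Gamma^{(2)}\cap\pi_1M'$ of index $O(n)$ in $\Gamma$ with $f_*\Gamma'\le\Lambda^{(2)}$. Fix $o\in\HH$ and define $R$ by $e^R=C'n\log(2n)$, with $C'$ a large constant. By cocompactness, the number of $\gamma\in\Gamma$ with $d(o,\gamma o)\le R$ is at least a constant times $e^R$. So some coset $\Gamma'\gamma$ contains more than $1+2R/\sys(M)$ of them. A coset of a cyclic subgroup cannot contain this many, and abelian subgroups of $\Gamma$ are cyclic. Hence three of them, $\gamma_1,\gamma_2,\gamma_3$, give non-commuting elements
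\[
\alpha=\gamma_2\gamma_1^{-1},\qquad\beta=\gamma_1\gamma_3^{-1}
\]
of $\Gamma'$. The translation lengths of $\alpha$, $\beta$ and $\alpha\beta$ are at most $2R$.

Suppose that $\epsilon Re^R$ is smaller than a suitable constant. By Wolpert's lemma, $f_*$ changes $|\tr\alpha|$, $|\tr\beta|$ and $|\tr\alpha\beta|$ by $O(\epsilon Re^R)<4^{1-d}$, so it preserves them. It also preserves the sign of $\tr\alpha\,\tr\beta\,\tr\alpha\beta$, which is independent of the lifts to $\mathrm{SL}_2(\mathbb R)$ and never vanishes on the connected Teichm\"uller space of $M'$. An irreducible pair in $\mathrm{SL}_2(\mathbb C)$ is determined up to conjugacy by these three traces. The two quaternion algebras are therefore isomorphic, a contradiction. Thus $\epsilon n\log^2(2n)$ is bounded below, which proves the theorem. \qed

\subsection{Outline of the paper}
The remaining sections prove Theorem \ref{model}. We cut $M$ into two polygons and label their corners by the parts of a partition of $F$ at scale $\delta$. Haar measure gives nonnegative weights on labelled polygons that balance along every edge. Integer weights of this kind can be glued, but in general only to a \emph{branched} cover.
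\begin{enumerate}
\item Section \ref{covers} shows that branching can be avoided if certain labels next to the curve $z$ are conditionally independent. We arrange this by averaging over small deformations of $\Gamma$, and we deduce Theorem \ref{model} from the Partition Lemma and the Rounding Theorem.
\item Section \ref{partitions} proves the Partition Lemma, which provides a partition of $F$ without rare transitions.
\item Section \ref{rounding} proves the Rounding Theorem, which replaces real weights by nonnegative integer weights with bounded error. This keeps the number of sheets per label bounded.
\end{enumerate}

\section{Constructing covers from labelled polygons}\label{covers}

Subsection \ref{gluing} gives a criterion for labelled polygons to produce an unbranched cover. Subsections \ref{recoupling} and \ref{haar} supply the tools for meeting it, and Subsection \ref{assembly} combines them.

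\subsection{Labelled polygons and the Gluing Lemma}\label{gluing}
The relations (\ref{relation}) give $M$ a cell structure with one vertex, an oriented edge for each $a\in\cA$, and two faces $P_1,P_2$. The loop $z$ cuts $M$ into subsurfaces $M_1,M_2$ of genus at least $3$, where $M_i$ is the image of $P_i$.

When discussing one face, we write its relation as $z=w_1\cdots w_m$, where $m\ge12$ and each $w_j$ is a generator or its inverse. Put $\gamma_j=w_1\cdots w_j$, so that $\gamma_0=1$ and $\gamma_m=z$. The corners of the face are numbered $0,\dots,m$. The $j$-th side joins corners $j-1$ and $j$, and the $z$-side joins corners $0$ and $m$. Each edge of $M$ appears as exactly two sides.

Let $\cS$ be a finite set of labels. A \emph{labelled polygon} is a face with labels $s_0,\dots,s_m\in\cS$ on its corners. A \emph{labelled edge} $(a;s,s')$ is an edge $a\in\cA$ with label $s$ at its start and $s'$ at its end. These are the cells of a $2$-complex $X(\cS)$ with vertex set $\cS$. We orient the polygons by the orientation of $M$.

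A real $2$-chain $c$ is a cycle exactly when each labelled edge $(a;s,s')$ receives the same total weight from the two $a$-sides. We denote this weight by $c(a;s,s')$. For a cycle, the total weight of the polygons with label $s$ at a given corner of a given face is the same for all corners, as one sees by going around the vertex of $M$. We denote it by $c(s)$.

\begin{definition}
Regard a nonnegative cycle as a measure on the labellings of each face. It has \emph{independent corners} if, on each face, $s_1$ and $s_m$ are conditionally independent given $s_0$, and $s_{m-1}$ and $s_0$ are conditionally independent given $s_m$.
\end{definition}

We need the following result of Neumann \cite[Lemma 3.2]{N}. Let $\Sigma$ be a compact connected orientable surface of positive genus with boundary, and prescribe a partition of $n$ for each boundary circle. Then $\Sigma$ has a connected $n$-sheeted cover with these boundary degrees if and only if the total number of parts is congruent to $n\chi(\Sigma)$ modulo $2$.

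\begin{lemma}[Gluing Lemma]
Let $c$ be a nonnegative cycle with independent corners. Assume that, for some $C$:
\begin{enumerate}
\item the coefficients of $c$ are rational with denominators at most $C$, the edge weights $c(a;s,s')$ are integers, and $0<c(s)\le C$ for all $s$;
\item the graph on $\cS$ that joins $s$ to $s'$ when $c(b_1;s,s')>0$ is connected.
\end{enumerate}
Then there are a transitive $\Gamma$-set $\Omega$ with $|\Omega|=O_C(|\cS|)$ and a surjection $\ell:\Omega\to\cS$ such that $c(a;\ell(\omega),\ell(\omega a))>0$ for all $\omega\in\Omega$ and $a\in\cA$.
\end{lemma}

\begin{proof}
\textbf{Refining the labels.} Let $\widehat\cS$ consist of $c(s)$ copies of each $s\in\cS$. Since
\[
c(s)=\sum_{s'}c(z;s,s')=\sum_{s'}c(z;s',s),
\]
there is a permutation $\zeta$ of $\widehat\cS$ that sends exactly $c(z;s,s')$ copies of $s$ to copies of $s'$, for all $s,s'$.

Distribute the weight of each polygon $(s_0,\dots,s_m)$ equally among the polygons $(u_0,\dots,u_m)$ in which $u_j$ is a copy of $s_j$ and $u_m=\zeta u_0$. The number of these is $c(z;s_0,s_m)\prod_{0<j<m}c(s_j)$. On either face, each $z$-edge $(u,\zeta u)$ now has weight $1$.

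We claim that for $a\ne z$, on either $a$-side, a pair of copies of $s$ and $s'$ has weight
\begin{equation}\label{refined}
\frac{c(a;s,s')}{c(s)c(s')}.
\end{equation}
This is immediate on sides $2,\dots,m-1$. On side $1$, the label $u_0$ determines $s_m$. By independence at corner $0$, the polygons with given $s_m,s_0,s_1$ have total weight $c(z;s_0,s_m)c(w_1;s_0,s_1)/c(s_0)$. Dividing by $c(z;s_0,s_m)c(s_1)$ gives (\ref{refined}). Independence at corner $m$ deals with side $m$ in the same way.

\textbf{Gluing the two halves.} The new weights have a common denominator $T=O_C(1)$. Multiply them by $T$ and take that many copies of each polygon. By (\ref{refined}), we can pair off all sides other than $z$-sides while respecting labels. The link of the vertex in $M_i$ is an interval, so no branching can occur. (This use of boundary vertices is familiar from \cite{C}.) We obtain covers $M_i'\to M_i$, possibly disconnected, whose vertices are labelled by $\widehat\cS$.

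\textbf{Matching the boundaries.} Let $Z_0$ be the cover of the circle $z$ with monodromy $\zeta$. The labels define $T$-sheeted covering maps $\partial M_i'\to Z_0$. Following the idea of Leighton's theorem \cite{L}, let $Z$ be the disjoint union of two copies of the fibre product $\partial M_1'\times_{Z_0}\partial M_2'$. Then $Z\to\partial M_i'$ has even degree $2T$, with an even number of circles over each circle. Every component of $M_i'$ has positive genus. By Neumann's result, $Z\to\partial M_i'$ extends to a cover $M_i''\to M_i'$ that is connected over each component.

Glue $M_1''$ to $M_2''$ along $Z$. The result is a cover of $M$ of degree $2T^2|\widehat\cS|=O_C(|\cS|)$. Its vertex set $\Omega$ is a $\Gamma$-set labelled by $\widehat\cS$, and hence by $\cS$. Every edge of the cover carries a pair of labels of positive weight.

It remains to check that the cover is connected. Any vertex of $M_1'$ and any vertex of $M_2'$ with the same label $u$ have a common preimage in $Z$. Since components have connected preimages, all points of $\Omega$ labelled $u$ lie in one component of the cover. By (\ref{refined}), if $c(b_1;s,s')>0$ then every pair of copies of $s$ and $s'$ appears on some edge. The second assumption now gives connectedness.
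\end{proof}

\subsection{The Recoupling Lemma}\label{recoupling}
Two variables that are jointly almost independent of a third can be made exactly independent of each other, without changing the joint law of either one with the third. Subscripts denote marginals.

\begin{lemma}[Recoupling Lemma]
Let $\pi$ be a probability measure on a finite product $I\times J\times L$, and let $\theta>0$. Suppose that $\pi_I,\pi_J\ge\theta$ everywhere and
\[
\|\pi-\pi_{IJ}\otimes\pi_L\|_1\le\theta^2/8 .
\]
Then there is a probability measure $\pi'$ with $\pi'_{IL}=\pi_{IL}$, $\pi'_{JL}=\pi_{JL}$ and $\pi'_{IJ}=\pi_I\otimes\pi_J$. If $\pi$ is rational with denominator $n$, then $\pi'$ is rational with denominator $O_n(1)$.
\end{lemma}

\begin{proof}
Discard the $l\in L$ of measure zero. The hypothesis says that the $\pi_L$-average of $\|\pi(\cdot,\cdot\mid l)-\pi_{IJ}\|_1$ is at most $\theta^2/8$. Let $L'$ be the set of $l$ for which $\pi(i\mid l)\ge\theta/2$ and $\pi(j\mid l)\ge\theta/2$ for all $i,j$. Markov's inequality gives $\pi_L(L')\ge1/2$. The matrix
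\[
\Delta(i,j)=\pi_I(i)\pi_J(j)-\sum_l\pi_L(l)\pi(i\mid l)\pi(j\mid l)
\]
has zero row and column sums. Its entries equal $\sum_l\pi_L(l)\big(\pi_I(i)-\pi(i\mid l)\big)\pi(j\mid l)$, so they are at most $\theta^2/8$ in absolute value. Set
\[
\pi'(i,j,l)=\pi_L(l)\left(\pi(i\mid l)\pi(j\mid l)+\frac{\mathbf 1_{L'}(l)}{\pi_L(L')}\Delta(i,j)\right).
\]
For $l\in L'$ the bracket is at least $\theta^2/4-2\cdot\theta^2/8=0$. The marginals and the bound on denominators can be read off from the formula.
\end{proof}

\subsection{Haar cycles}\label{haar}
Identify the Lie algebra $\mathfrak g$ of $G$ with $\mathbb R^3$ by an orthonormal basis.

\begin{proposition}\label{deform}
There is a smooth family of homomorphisms $\rho_t:\Gamma\to G$, for $t\in\mathfrak g$ near $0$, such that $\rho_0$ is the inclusion and, on each face,
\[
\rho_t(\gamma_j)=\gamma_j\quad(j=0,1,m-1,m),\qquad
\rho_t(\gamma_j)=\gamma_j\exp t\quad(j=2,m-2).
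\]
\end{proposition}

\begin{proof}
On $P_1$, keep $a_1$ and $b_3$ fixed, and replace $b_1$ and $a_3$ by $b_1\exp t$ and $a_3\exp t$. The commutator map $G\times G\to G$ is a submersion at any pair with no common nonzero $\Ad$-fixed vector \cite{G}. This applies to $(a_2,b_2)$, since these are hyperbolic elements with different axes. So we can vary $a_2,b_2$ smoothly with $t$ in such a way that the product of the three commutators remains $z$. The required identities follow from $\gamma_2=a_1b_1$, $\gamma_{m-1}=zb_3$ and $\gamma_{m-2}=zb_3a_3$.

On $P_2$, do the same with the first, second and last commutators, and leave the other generators fixed. The two deformations agree on $z$, so they define a homomorphism of $\Gamma$.
\end{proof}

We call $z$, and the edges $w_1^{\pm1}$ and $w_m^{\pm1}$ of each face, \emph{rigid}. They are not moved by $\rho_t$.

From now on, labels are the parts of a finite Borel partition $\cQ$ of $F$. The \emph{Haar cycle} $\mu_t$ gives the polygon $(Q_0,\dots,Q_m)$ the weight
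\[
\vol\{x\in F: x\rho_t(\gamma_j)\in Q_j\text{ for all }j\}.
\]
By invariance of volume, both $a$-sides give the edge $(a;Q,Q')$ the weight $\vol(Q\rho_t(a)\cap Q')$. So $\mu_t$ is a cycle, and $\mu_t(Q)=\vol Q$.

\begin{definition}
An edge $(a;Q,Q')$ is \emph{$(t,\tau)$-good} if the sets $Q\rho_t(a)$ and $Q'$ are at distance at most $\tau$. A polygon is $(t,\tau)$-good if all its sides are, and a chain is $(t,\tau)$-good if it is supported on such cells. A \emph{$(\sigma,k)$-partition} is a partition into nonempty Borel sets of diameter at most $\sigma$ such that every ball of radius $\sigma$ meets at most $k$ parts.
\end{definition}

The next two statements are proved in Sections \ref{partitions} and \ref{rounding}.

\begin{lemma}[Partition Lemma]
There is $\eta>0$ such that, for all small $\delta$, $F$ has a finite partition $\cS$ into nonempty Borel sets of diameter $O(\delta)$ with
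\[
d(Sa,S')\le\eta\delta\quad\Longrightarrow\quad\vol(Sa\cap S')\ge\eta\delta^3
\]
for all $S,S'\in\cS$ and $a\in\cA$.
\end{lemma}

\begin{theorem}[Rounding Theorem]
There are constants $r,\sigma_0>0$ depending only on $M,N$, and a constant $C_k$ for each $k$, with the following property. Let $\sigma\le\sigma_0$ and $|t_0|\le\sigma_0$, and let $\cQ$ be a $(\sigma,k)$-partition. Let $\mu=\int\mu_t\,d\nu(t)$, where $\nu$ is a probability measure on $\{|t-t_0|\le\sigma\}$. Then for every real $T\ge C_k\sigma^{-3}$ there is a nonnegative, integral, $(t_0,r\sigma)$-good cycle $c$ with
\[
\|c-T\mu\|_\infty\le C_k .
\]
\end{theorem}

It matters below that $r$ does not depend on $k$.

\subsection{Proof of Theorem \ref{model}}\label{assembly}
We choose a large integer $K$, then a large number $A$, and then let $\delta$ be small. Neither $K$ nor $A$ depends on $\delta$.

Take $\cS$ from the Partition Lemma. Each $Sa$ meets some part, so
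\[
\eta\delta^3\le\vol S\le C_1\delta^3\qquad(S\in\cS)
\]
for a constant $C_1$. Hence $|\cS|=O(\delta^{-3})$, and a ball of radius $R\delta$ meets $O_R(1)$ parts. Let $\mu$ be the average of the Haar cycles $\mu_t$ over the cube $[-K\delta,K\delta]^3$.

\textbf{Step 1: an integral cycle.} Fix an integer $n_0\ge r/\eta$ and put $\sigma=\delta/n_0$. Refine $\cS$ to a $(\sigma,k)$-partition $\cQ$ with $k=O(1)$. Divide the cube into $J=(2Kn_0)^3$ cubes of side $\sigma$. Apply the Rounding Theorem to the uniform measure on each of them, with $t_0$ its centre and $T=A\delta^{-3}/J$. This is allowed when $A$ is large in terms of $K$. Add the resulting cycles, and replace each label in $\cQ$ by the part of $\cS$ that contains it.

We obtain a nonnegative integral cycle $c$ in $X(\cS)$ with
\begin{equation}\label{approx}
\|c-A\delta^{-3}\mu\|_\infty=O_K(1).
\end{equation}
Both $c$ and $\mu$ are $(0,O_K(\delta))$-good, and only $O_K(1)$ such polygons have a given label at a given corner. So (\ref{approx}) also holds for edge weights and vertex weights. In particular, for large $A$,
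\[
0<c(S)\le AC_1+O_K(1).
\]

Suppose that $a$ is rigid and $c(a;S,S')>0$. Since $\rho_{t_0}(a)=a$ for every centre $t_0$, we have $d(Sa,S')\le r\sigma\le\eta\delta$. The Partition Lemma gives $\mu(a;S,S')\ge\eta\delta^3$. Thus, for large $A$,
\begin{equation}\label{theta}
\frac{c(a;S,S')}{c(S)},\ \frac{c(a;S,S')}{c(S')}\ \ge\ \theta:=\frac{\eta}{2C_1}.
\end{equation}
The constant $\theta$ does not depend on $K$, $A$ or $\delta$.

\textbf{Step 2: almost independence.} Fix a face and a label $S$. Let $\pi$ and $\pi^\mu$ be the laws of $(s_m,s_1,s_2)$ given $s_0=S$, under $c$ and $\mu$ respectively. By (\ref{approx}), $\|\pi-\pi^\mu\|_1=O_K(1/A)$. By Proposition \ref{deform}, $\pi^\mu$ is the law of the labels of
\[
xz,\qquad x\gamma_1,\qquad x\gamma_2\exp t,
\]
where $x$ is uniform in $S$ and $t$ is independent of $x$ and uniform in the cube.

For $x,x'\in S$ we have $x'\gamma_2=x\gamma_2\exp v$ with $|v|=O(\delta)$. The map $t\mapsto\log(\exp v\exp t)$ is $O(\delta)$-close to the identity in $C^1$. It therefore changes the uniform measure on the cube by $O(1/K+\delta)$ in total variation. So the conditional law of $s_2$ given $x$ varies with $x$ by $O(1/K+\delta)$, while $s_m$ and $s_1$ are functions of $x$. Writing $I,J,L$ for the supports of the three marginals of $\pi$, we conclude that
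\[
\|\pi-\pi_{IJ}\otimes\pi_L\|_1=O(1/K+\delta)+O_K(1/A).
\]
Our order of choices makes this at most $\theta^2/8$. Together with (\ref{theta}), this verifies the hypotheses of the Recoupling Lemma.

The same argument applies to the law of $(s_0,s_{m-1},s_{m-2})$ given $s_m=S$. One uses $xz$, which is uniform in $S$, in place of $x$.

\textbf{Step 3: exact independence.} On each face, modify $c$ as follows. Keep the joint weights of all labels other than $s_1$. Then draw $s_1$ from the conditional law $\pi'(\,\cdot\mid s_m,s_2)$, where $\pi'$ is the recoupled measure belonging to $s_0$. Because $\pi'_{IL}=\pi_{IL}$, the new law of $(s_m,s_1,s_2)$ given $s_0$ is $\pi'$. Because $\pi'_{JL}=\pi_{JL}$, the joint weights of $(s_0,s_1,s_2)$ are unchanged. So no edge weight changes, and $s_1$ is now independent of $s_m$ given $s_0$.

This operation does not affect the joint weights of $(s_0,s_{m-2},s_{m-1},s_m)$. We may therefore redraw $s_{m-1}$ in the same manner, which in turn does not affect $(s_m,s_0,s_1)$. The outcome is a nonnegative cycle $c'$ with independent corners, with the same edge weights as $c$, and with denominators $O_{K,A}(1)$.

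\textbf{Step 4: gluing.} Let $S',S''$ be parts at distance at most $\delta$, and choose $S$ with $Sb_1\cap S'\ne\emptyset$. For $x\in S$, all points of $S'\cup S''$ are within $O(\delta)$ of $xb_1$. Recall that $\rho_t(b_1)=b_1\exp t$. For large $K$, it follows that $\mu(b_1;S,S')$ and $\mu(b_1;S,S'')$ are at least a constant times $K^{-3}\delta^3$. For large $A$, the corresponding weights of $c'$ are then positive. Since $F$ is connected, so is the graph in the Gluing Lemma.

Apply that lemma to $c'$, and let $\phi(\omega)$ be any point of the part $\ell(\omega)$. We have $|\Omega|=O(\delta^{-3})$. Every edge of positive weight is $(0,O(\delta))$-good, so $(\Omega,\phi)$ is an $O(\delta)$-model. Its image meets every part of $\cS$, and so is $O(\delta)$-dense. \qed

\begin{remark}
If no bound on the degree is wanted, Step 1 can be replaced by approximating $\mu$ by a rational cycle with the same support. Hence Sections 1--3 already contain a proof of the Ehrenpreis conjecture.
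\end{remark}

\section{Proof of the Partition Lemma}\label{partitions}

We start from a partition bounded by spheres. We then force every possible transition to have definite volume by relabelling a small ball.

Let $L\ge1$ be a Lipschitz constant for right multiplication by the elements of $\cA^{\pm1}$. Choose and order a maximal $\delta$-separated subset of $F$. Assign $x\in F$ to a point $s$ of this set if $d(x,s)<\delta/2$. If there is no such $s$, assign $x$ to the first $s$ with $d(x,s)<\delta$. This gives parts $V_s$ with
\[
B(s,\delta/2)\subset V_s\subset B(s,\delta).
\]
The assignment is locally constant outside the union $\Sigma$ of the spheres bounding these balls.

Call $(a,s,s')$ a \emph{request} if $a\in\cA$ and $d(V_sa,V_{s'})\le\delta$. Only $O(1)$ requests have $s$ in a given ball of radius $O(\delta)$.

\textbf{Claim.} For a small enough constant $\tau>0$ and all small $\delta$, we can choose a \emph{centre} $y\in B(s,\delta/2)a$ for each request, so that:
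\begin{enumerate}
\item the centres of different requests are more than $\tau\delta$ apart;
\item for each centre $y$ and each $b\in\cA^{\pm1}$, the point $yb$ is more than $\tau\delta$ away from $\Sigma$ and from every centre, including $y$.
\end{enumerate}

\begin{proof}[Proof of the claim]
Choose the centres one at a time. The available region has volume at least a constant times $\delta^3$, and it has diameter $O(\delta)$. Within it, the conditions involving $\Sigma$ exclude volume $O(\tau\delta^3)$. The conditions involving an earlier centre $y'$ hold if $y$ is more than $L\tau\delta$ from $y'$ and from all $y'b$. This excludes volume $O(\tau^3\delta^3)$.

Finally, suppose that two points $y$ and $y\exp v$ of the region, with $|v|=O(\delta)$, are both moved at most $\tau\delta$ by $b$. Since $y\exp(v)b=yb\exp(\Ad(b^{-1})v)$, we get
\[
|\Ad(b^{-1})v-v|=O(\tau\delta+\delta^2).
\]
As $\Ad(b)$ is not the identity, $v$ lies in a slab of width $O(\tau\delta+\delta^2)$. This excludes volume $O((\tau+\delta)\delta^3)$. For small $\tau$ and $\delta$, some point of the region survives.
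\end{proof}

Put $\tau'=\tau/(10L)$. For the centre $y$ of a request $(a,s,s')$, transfer the \emph{island} $I_y=B(y,\tau'\delta)$ to the part indexed by $s'$. The islands are disjoint, and the new parts have diameter $O(\delta)$. Let $\cS$ be the new partition. For $b\in\cA^{\pm1}$, the ball $B(yb,\tau\delta/2)$ contains $I_yb$ and misses $\Sigma$ and all islands. So it lies in a single part of $\cS$.

Choose $\eta\le\tau'/2$ so small that every island has volume at least $\eta\delta^3$. If $d(Sa,S')\le\eta\delta$, there are $x\in S$ and $x'\in S'$ with $d(xa,x')<\tau'\delta$. There are three cases.
\begin{enumerate}
\item If $x\in I_y$, then $x'\in B(ya,\tau\delta/2)$. Hence $I_ya\subset Sa\cap S'$.
\item If $x'\in I_y$, then $x\in B(ya^{-1},\tau\delta/2)$. Hence $I_y\subset Sa\cap S'$.
\item If neither point is in an island, then $x\in V_s$ and $x'\in V_{s'}$, where $s,s'$ index $S,S'$. So $(a,s,s')$ is a request. Its centre $y$ has $ya^{-1}\in V_s$, and again $I_y\subset Sa\cap S'$.
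\end{enumerate}
In each case $\vol(Sa\cap S')\ge\eta\delta^3$. \qed

\section{Proof of the Rounding Theorem}\label{rounding}

We show that a good cycle is, up to a bounded error, the sum of an integral cycle and a real combination of cycles with small support. Rounding the coefficients of that combination gives an integral cycle, whose negative coefficients we then remove.

In this section $x\cdot\gamma$ means $x\rho_{t_0}(\gamma)$, and $X=X(\cQ)$. A \emph{bounded} radius is one bounded in terms of $M$ and $N$ alone, independently of $k$.

\subsection{Boxes and tubes}
Lift the cell structure of $M$ to $\HH$, and identify the vertices with $\Gamma$. The faces are embedded, because $\gamma_0,\dots,\gamma_m$ are distinct elements of the free subgroup $\pi_1M_i$. Let $\widetilde X\to X$ be the corresponding $\Gamma$-cover. Its cells are the cells of $\HH$ with a label at each vertex.

We compare $\widetilde X$ with $Y=F\times\HH$, on which $\Gamma$ acts freely by
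\[
\gamma(x,p)=(x\cdot\gamma^{-1},\gamma p).
\]
The quotient $E=\Gamma\backslash Y$ is a closed $5$-manifold.

Let $D_R\subset\HH$ be the open ball of radius $R$ about the vertex $1$. For $x\in F$, define the \emph{tube}
\[
U(x,R)=B(x,R\sigma)\times D_R\subset Y .
\]
Define the \emph{box} $\cB(x,R)\subset\widetilde X$ to consist of the cells that lie over cells contained in $D_R$, and whose label at each vertex $\gamma$ is within distance $R\sigma$ of $x\cdot\gamma$. Tubes of bounded radius are contractible if $\sigma_0$ is small enough.

\begin{lemma}[Box Lemma]
For each $R\ge1$ there is $R'$, independent of $k$, such that the following hold.
\begin{enumerate}
\item If $\gamma\cB(y,R)$ meets $\cB(x,R)$, or $\gamma U(y,R)$ meets $U(x,R)$, then $\gamma\cB(y,R)\subset\cB(x,R')$ and $\gamma U(y,R)\subset U(x,R')$.
\item The cells of $\cB(x,R)$ are $(t_0,R'\sigma)$-good. Every $(t_0,R\sigma)$-good cell lies in a translate of a box of radius $R'$.
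\item The box $\cB(x,R)$ has $O_{R,k}(1)$ cells. As $x$ runs over a $\sigma$-separated set, a given cell of $X$ lies in the image of $O_R(1)$ of these boxes.
\item Every integral $1$-cycle in $\cB(x,R)$, and every integral $0$-chain there with coefficient sum zero, bounds an integral chain in $\cB(x,R')$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first three statements follow because only $O_R(1)$ elements of $\Gamma$ are involved, and they act on $F$ with Lipschitz constant $O_R(1)$. For instance, either hypothesis in the first statement gives $\gamma\in D_{2R}$ and $d(y,x\cdot\gamma)=O_R(\sigma)$.

For the last statement, call the part containing $x\cdot\gamma$ the \emph{preferred} label at $\gamma$. The cells with only preferred labels form a copy of $\HH$, in which cycles over $D_R$ bound over a larger ball. Every vertex of the box is joined by an edge to a preferred vertex. This settles the case of $0$-chains.

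A $1$-cycle is a sum of closed edge paths. Let $u,v,u'$ be consecutive vertices of such a path, and let $v^*$ be the preferred vertex over the same point of $\HH$ as $v$. Suppose first that the two edges project to the two sides of a corner of a face. Give the other vertices of this face their preferred labels. The two polygons obtained by using $v$ or $v^*$ at the corner show that the paths $uvu'$ and $uv^*u'$ are homologous.

In general, going around the vertex gives a sequence $u=u_0,u_1,\dots,u_n=u'$, with $n\geq1$ and with $u_1,\dots,u_{n-1}$ preferred, such that each path $u_jvu_{j+1}$ projects to a corner. Adding the $n$ homologies again replaces $uvu'$ by $uv^*u'$. We can thus make all vertices of the path preferred, one at a time. We use only faces that meet $D_R$, and only preferred labels or labels already on the path.
\end{proof}

\subsection{Comparison of chains}\label{comparison}
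We use the method of acyclic carriers. Consider $\Gamma$-equivariant linear maps between groups of cellular chains in $\widetilde X$ and of singular chains in $Y$. Call such a map \emph{local} if each generator and its image lie in the same translate of a box or tube, as appropriate, with a common centre and bounded radius. By the first part of the Box Lemma, a local map sends a chain in any box or tube of bounded radius into one with the same centre and bounded radius.

The cycle $\mu$ is $(t_0,r_0\sigma)$-good for a bounded $r_0$. Let $\widetilde X_0\subset\widetilde X$ be the subcomplex of $(t_0,r_0\sigma)$-good cells. We define three local maps with integer coefficients. Each is defined by induction on dimension, on one generator from each $\Gamma$-orbit, and is then extended equivariantly.

\begin{enumerate}
\item A chain map $\iota$ from $\widetilde X_0$ to the singular chains of $Y$. Send a vertex in a box to a point of the corresponding tube. For an edge or polygon $e$, fill $\iota\partial e$ in a tube of bounded radius.

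Now fix a bounded $R_1$, and call a singular simplex \emph{small} if it lies in a translate of a tube of radius $R_1$. We take $R_1$ large enough that these translates cover $Y$ and that all simplices used by $\iota$ are small. By barycentric subdivision, the images of small simplices compute the homology of $E$.

\item A chain map $\Psi$ from small chains of dimension at most $2$ to $\widetilde X$. Send a point in a tube to a vertex of the corresponding box. For a simplex $\Delta$ of dimension $1$ or $2$, fill $\Psi\partial\Delta$ by the last part of the Box Lemma, choosing a filling of least $\ell^1$-norm in the box. Boxes have $O_k(1)$ cells, so only $O_k(1)$ filling problems arise up to isomorphism. Hence $\|\Psi\Delta\|_1=O_k(1)$.

\item A map $h$ from vertices and edges of $\widetilde X_0$ to chains in $\widetilde X$ of one higher dimension, with
\[
\partial hv=v-\Psi\iota v,\qquad\partial he=e-\Psi\iota e-h\partial e .
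\]
The right sides are cycles in translates of boxes of bounded radius, so the Box Lemma fills them.
\end{enumerate}
These maps descend to $X$ and $E$.

For a polygon $p$ of $\widetilde X_0$ and a small $3$-simplex $\Delta$, the chains
\[
p-\Psi\iota p-h\partial p\qquad\text{and}\qquad\Psi\partial\Delta
\]
are $2$-cycles. Each lies in a translate of a box $\cB(x,R_2)$, where $R_2$ is bounded and $x$ belongs to a fixed maximal $\sigma$-separated set. Let $\cL$ be the real span of the images in $X$ of all $2$-cycles in these boxes. Since $\partial\mu=0$, we obtain
\begin{equation}\label{local}
\mu-\Psi\iota\mu\in\cL,\qquad\Psi(\text{boundary of a small real $3$-chain})\in\cL .
\end{equation}

By the third part of the Box Lemma, the real $2$-cycles in each box have a basis of integral cycles with coefficients $O_k(1)$, and each polygon of $X$ lies under a bounded number of the boxes. Expand an element of $\cL$ in these bases and round each coefficient down. This proves:
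\begin{equation}\label{roundL}
\text{each element of $\cL$ is within $O_k(1)$ of an integral cycle in $\cL$,}
\end{equation}
where distance is measured in the supremum norm.

\subsection{An integral cycle}
As $t_0$ varies in a small ball, the manifolds $E$ form a smooth fibre bundle, which we trivialize. So the following choices can be made once, and the estimates are uniform in $t_0$.

Fix smooth integral cycles $\xi_1,\dots,\xi_b$ spanning $H_2(E;\mathbb R)$. Subdivide each into $O(\sigma^{-2})$ triangles whose diameter is a small multiple of $\sigma$. Composing the flows of finitely many vector fields that span $TE$ gives diffeomorphisms $\Theta_v$ of $E$, isotopic to the identity and indexed by $v$ in a small closed cube, such that $v\mapsto\Theta_v(e)$ is a submersion for every $e\in E$. We take the subdivision fine enough that all triangles of $\xi_i$ and $\Theta_v\xi_i$ are small. Let $\bar\xi_i$ be the average of the cycles $\Theta_v\xi_i$ over a grid of mesh $\sigma$ in the cube. It is homologous to $\xi_i$.

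We claim that
\begin{equation}\label{spread}
\|\Psi\bar\xi_i\|_\infty=O_k(1).
\end{equation}
Fix a polygon $p$ of $X$. By the Box Lemma, $\Psi(\Theta_v\Delta)$ can involve $p$ only if $\Theta_v\Delta$ lies in the image of one tube of bounded radius, which depends only on $p$. The $O(\sigma)$-neighbourhood of this image has volume $O(\sigma^3)$. By compactness, the submersions $v\mapsto\Theta_v(e)$ push Lebesgue measure forward to measures of uniformly bounded density. So for each triangle $\Delta$, the event above occurs for a proportion $O(\sigma^3)$ of the grid. There are $O(\sigma^{-2})$ triangles, and each contributes $O_k(1)$ when the event occurs. This proves (\ref{spread}).

Write $[\iota(T\mu)]=\sum\lambda_i[\xi_i]$ with $\lambda_i\in\mathbb R$. Then $\iota(T\mu)$ is homologous to $\sum\lfloor\lambda_i\rfloor\xi_i+\sum(\lambda_i-\lfloor\lambda_i\rfloor)\bar\xi_i$ through small chains. By (\ref{local}),
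\[
T\mu-\sum_i\lfloor\lambda_i\rfloor\Psi\xi_i-\sum_i(\lambda_i-\lfloor\lambda_i\rfloor)\Psi\bar\xi_i\in\cL .
\]
The first sum is integral, and the second is $O_k(1)$ by (\ref{spread}). Now (\ref{roundL}) gives an integral cycle $c_0$ with
\begin{equation}\label{czero}
\|c_0-T\mu\|_\infty=O_k(1).
\end{equation}
It is supported in images of boxes of bounded radius. So it is $(t_0,r_1\sigma)$-good for a bounded $r_1$.

\subsection{Removing negative coefficients}
Let $p$ be a polygon with $c_0(p)<0$. Since $\mu\ge0$, (\ref{czero}) gives $|c_0(p)|=O_k(1)$. Lift the face of $p$ to the face $\widetilde P\subset\HH$ with vertices $\gamma_0,\dots,\gamma_m$. Let $W$ be the union of the faces that share a vertex with $\widetilde P$, and pick a point $x_p$ in the label of $p$ at corner $0$.

Each pair $(x,t)$ with $x\in B(x_p,\sigma)$ and $|t-t_0|\le\sigma$ labels the vertices of $W$, by giving $\gamma$ the part that contains $x\rho_t(\gamma)$. All these labellings lie in one box of bounded radius, so there are $O_k(1)$ of them. One of them, $\lambda$, therefore occurs on a set of $(\vol\times\nu)$-measure at least $\sigma^3/C_k'$, where $C_k'$ depends only on $k,M,N$. By invariance of volume,
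\begin{equation}\label{popular}
\mu(P,\lambda)\ge\sigma^3/C_k'\qquad\text{for every face }P\subset W ,
\end{equation}
where $(P,\lambda)$ denotes the image in $X$ of $P$ labelled by $\lambda$.

Let $\lambda'$ agree with $p$ on the vertices of $\widetilde P$ and with $\lambda$ elsewhere. Put
\[
\Xi_p=\sum_{P\subset W}\big((P,\lambda')-(P,\lambda)\big).
\]
This is a cycle, because any edge whose labels have changed has both adjacent faces in $W$. One of its positive terms is $p$. It lies in the image of a box of bounded radius about $x_p$, so it is $(t_0,r\sigma)$-good for a bounded $r\ge r_1$. Define
\[
c=c_0+\sum_{p:\ c_0(p)<0}|c_0(p)|\,\Xi_p .
\]
Each polygon occurs in $O_k(1)$ of the $\Xi_p$, so $\|c-T\mu\|_\infty\le C_k''$ for some constant $C_k''$.

If a polygon $q$ occurs as a negative term in some $\Xi_p$, then (\ref{popular}) gives
\[
c(q)\ge T\sigma^3/C_k'-C_k'',
\]
which is nonnegative when $T\ge C_k'C_k''\sigma^{-3}$. Any other polygon $q$ receives only nonnegative contributions, and it receives at least $|c_0(q)|$ if $c_0(q)<0$. Hence $c\ge0$. This proves the Rounding Theorem, and with it Theorems \ref{model}, \ref{main} and \ref{ubiq}. \qed

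\end{document}
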